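\documentclass[12pt,leqno]{amsproc}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\DD}{{\mathbf D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{\bf {\em Proof.}} }
\title{Biliaison on Normal and Nonsingular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, in characteristic zero, that two reduced subschemes of $\PP^n$ of
codimension at least three that are evenly Gorenstein linked can be joined by
linear equivalences, modulo hyperplane sections, on normal arithmetically
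Cohen--Macaulay varieties.

For nonsingular curves the whole chain can be made nonsingular. Thus two
nonsingular curves in $\PP^n$ are joined by biliaisons on nonsingular surfaces
if and only if their Rao modules agree up to shift.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

An {\em elementary biliaison} replaces a divisor $V$ on an arithmetically
Cohen--Macaulay (ACM) scheme $X\subseteq\PP^n$ by a divisor $V'\sim V+hH$,
where $H$ is the hyperplane class. Hartshorne \cite{GDB} developed this notion
for generalized divisors. Taking $X$ generically Gorenstein, he proved that
biliaisons are even Gorenstein liaisons, that they join every standard
determinantal scheme to a linear variety, and that in codimension three they
generate even strict Gorenstein liaison \cite[3.5, 4.1, 5.1]{GDB}. His schemes
$X$ are allowed to be reducible and nonreduced.

The purpose of this paper is to show that for reduced schemes, all of even
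Gorenstein liaison can be carried out with ordinary divisors on normal
varieties. We work over an algebraically closed field $k$ of characteristic
zero. Our main result $(5.1)$ says that {\em two reduced schemes of any
codimension $c\ge3$ that are evenly Gorenstein linked are joined, through
reduced schemes, by elementary biliaisons on normal {\em ACM} varieties. If
they are nonsingular of dimension at most one, then these varieties and all the
intermediate schemes can be taken nonsingular.}

As applications we extend Rao's theorem \cite{R} to nonsingular curves on
nonsingular surfaces in $\PP^n$ $(5.2)$, and we join every reduced ACM scheme
to a linear variety by biliaisons on normal varieties $(5.3)$. We also answer,
for reduced schemes, the two parts of \cite[Question 1.2]{H3}. These ask
whether strict links and biliaisons on ACM schemes satisfying $G_1$ (Gorenstein
in codimension one) generate Gorenstein liaison and even Gorenstein liaison.
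Reducedness cannot be dropped $(5.5)$, and the nonsingular statement is false
for threefolds $(5.6)$.

Among earlier results, Casanellas and Hartshorne \cite[6.2]{CH} classified
curves on a singular quadric threefold up to biliaison by their Rao modules.
Eisenbud, Hartshorne and Schreyer \cite{EHS} linked twenty general points of
$\PP^3$ to a point, and left open whether strict links suffice. Recently
Somasundaram \cite{So}, building on \cite{CDH}, proved that all
zero-dimensional schemes and all ACM curves are in the Gorenstein liaison class
of a complete intersection. His theorem allows arbitrary Gorenstein links, with
no condition on singularities.

Like \cite{So}, we work on complete intersections $Y$ in which our schemes have
codimension two. Section~1 refines the exchange argument of \cite[\S3]{CH} so
as to control singularities. In section~2 we attach a biliaison class to a
module, and show that it does not depend on $Y$. (For other uses of modules in
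liaison see \cite{YI}, \cite{N}.) The freedom to change $Y$ lets us split
extensions by Cohen--Macaulay modules in section~3. What remains is a problem
about cycles, which we solve in section~4 by linking one-parameter families.

\section{Biliaison on a complete intersection}

Let $R=k[x_0,\dots,x_n]$ and fix $c$ with $3\le c\le n$. Modules are finitely
generated and graded. A module is {\em pure} if all its associated primes have
height $c$, and {\em CM} if it is pure and Cohen--Macaulay. A subscheme $V$ is
pure if $R/I_V$ is. We write MCM for maximal Cohen--Macaulay. The letters
$A,D,S,W$ denote complete intersections and also their homogeneous coordinate
rings.

We treat two cases together, by means of an integer $e$:
\[
\mbox{(A)}\quad e=c,\qquad\qquad \mbox{(B)}\quad e=c+1=n.
\]
{\em In sections $1$--$4$, local assertions (nonsingular, locally free,
disjoint, and so on) refer only to points of codimension $\le e$ in $\PP^n$.
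A finite set of points means a finite set of points of codimension $e$.}
In case (B), the case of curves, this is the usual language.

We call a scheme {\em good} if it is nonsingular in this sense. In case (A), a
pure scheme is good when it is reduced, and an ACM scheme of codimension $c-1$
is good when it is a normal variety.

\head{Definition.} For good pure schemes we write $V\approx V'$ if they are
joined, through good pure schemes, by elementary biliaisons on good ACM schemes
whose ideals have at most $c$ generators.

A pure scheme is {\em mild} if it is reduced and, in case (B), has only planar
singularities. A module is {\em admissible} if it is pure and is killed by the
ideal of a mild scheme.

\bigskip
We use Bertini's theorem in the following form \cite{K}. Given bundles of ranks
$p\le q$ on a nonsingular variety, take a general map between them, from a
space of maps generating the sheaf ${\mathcal H}om$. Then the locus where its
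rank equals $p-i$ is empty or nonsingular of codimension $i(q-p+i)$. This holds
simultaneously on any finite collection of nonsingular locally closed
subvarieties. General elements of a module are always taken of large degree.

\head{Lemma 1.1.} {\em Let $Z\subseteq W$ be mild, with $W$ nonsingular along
$Z$, and let $f$ be general in an ideal defining $Z$ on $W$. If $W$ has
codimension $\le c-2$, then $W\cap\{f=0\}$ is nonsingular outside $\Sing W$.
If $W$ is good of codimension $c-1$, then $W\cap\{f=0\}$ is mild.}

\pf Off $Z$ we apply Bertini. In the first case, on the nonsingular part of
$Z$, $df$ is a general section of the conormal bundle. This has rank $\ge2$, so
$df$ has no zeros. At each of the finitely many singular points of $Z$ the
ideal contains a regular parameter, and so $f$ is one. In the second case we
get a reduced divisor on a good scheme.

\bigskip
Hence a mild scheme lies in a mild complete intersection
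$A=R/(f_1,\dots,f_c)$ such that any $c-1$ of the $f_i$ define a good scheme.
We call such an $A$ an {\em envelope}.

\head{Definition.} A {\em frame} is a complete intersection $Y$ of codimension
$c-2$ with finitely many singular points. Its coordinate ring $B$ is a normal
Gorenstein domain. It is a frame {\em for} a module $M$ if $M$ is a $B$-module
whose support misses $\Sing Y$.

\bigskip
If $Y$ is a frame for an admissible $M$, then by $(1.1)$ a general hypersurface
section of $Y$ containing $\Supp M$ is good. Conversely, a complete
intersection of codimension $c-2$ with a good hypersurface section $S$ is a
frame for every $S$-module, since a component of its singular locus of
codimension $<e$ would meet $S$.

\head{Lemma 1.2.} {\em Let $V$ be a pure subscheme of a frame $Y$, and let
\[
0\to L\to N\to I_{V,Y}(a)\to0
\]
be exact, with $L$ an {\em MCM} module of rank one. For $b\gg0$, let
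$s:L(-b)\to N$ be general in a space of maps generating ${\mathcal H}om(L,N)$
off $\Sing Y$. Then the cokernel of $s$ is $I_{V',Y}(a+b)$ with $V'$ pure, the
image of $L(-b)\to I_{V,Y}(a)$ defines an {\em ACM} divisor $X$ on $Y$, and
$V'\sim V+bH$ on $X$.

If $V$ is good and $N$ is locally free outside a finite set, then $X$ and $V'$
are nonsingular outside $\Sing Y$.}

\pf The first part is as in \cite[3.3, 3.4]{CH}. The cokernel of $s$ is free at
primes of $B$ of height $\le1$. By the depth lemma it has depth $\ge1$ in
height $2$ and depth $\ge2$ in height $\ge3$, as $I_{V,Y}$ does. Its
determinant is $B(a+b)$, so it has the form stated. The maps
$L\to I_{V',Y}(a+b)$ and $L(-b)\to I_{V,Y}(a)$ are both given by the
determinant of $L\oplus L(-b)\to N$, so they define the same divisor $X$. It is
ACM because $L$ is MCM. Comparing cokernels gives
$I_{V',X}(a+b)\cong I_{V,X}(a)$.

Now let $V$ be good. Off $\Sing Y$, the divisor $X$ is general in a linear
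system with base scheme $V$, so is nonsingular as in $(1.1)$. Where $N$ is
locally free, $V'$ is nonsingular by Bertini. At each of the finitely many
other points, $V$ is defined by part $x,y$ of a regular system of parameters,
and $N$ is the quotient of $\OO^3$ by one vector $(x,y,z)$. Then $V'$ is
defined by $x-\alpha z$, $y-\beta z$, where $\alpha,\beta$ have general
residues, so it is nonsingular there too.

\bigskip
We need only one kind of nonfree $L$. Call a frame {\em nodal} if it is given
as $B=W/(uu'+vv')$, where $u,v$ is a regular sequence on $W$, and $u,v,u',v'$
is a regular system of parameters of $W$ at each of their common zeros. These
zeros are the {\em nodes}; they occur only in case (B). The frame may have
other singular points. Put $L=(u,v)B$, and let $L'$ be the module of relations
between $u$ and $v$. Both are MCM of rank one with two generators, and are
locally free away from the nodes.

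At a node, $L^*\cong L'$ is generated by the inclusion $\iota_1$ and the map
$\iota_2$ sending $u,v$ to $-v',u'$. From this one reads off three local facts,
which also hold with $L$ and $L'$ interchanged.
\begin{itemize}
\item[(N1)] The image of any minimal generator of $L^*$ defines a nonsingular
surface.
\item[(N2)] The endomorphisms of $L$ that factor through a free module form
the maximal ideal $\fm$.
\item[(N3)] The cokernel of $(\iota_1,\iota_2):L\to\OO^2$ is isomorphic to $L'$.
\end{itemize}

\head{Proposition 1.3.} {\em Let $V,V'$ be good pure subschemes of a frame $Y$,
missing $\Sing Y$, with exact sequences
\[
0\to E\to N\to I_{V,Y}(a)\to0,\qquad 0\to E'\to N\to I_{V',Y}(a')\to0 .
\]
Assume one of the following.}
\begin{itemize}
\item[(a)] {\em $E$ and $E'$ are free.}
\item[(b)] {\em $Y$ is nodal, and each of $E,E'$ is the direct sum of a free
module and a locally free extension of a twist of $L$ by a twist of $L'$.}
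\end{itemize}
{\em Then $V\approx V'$. In case {\em (a)} all the biliaisons take place on
complete intersections.}

\pf A general element of $\Ext^1_B(I_{V,Y},B)$ gives an extension $N^+$ of
$I_{V,Y}(a)$ by some $B(d)$ that is locally free outside a finite set. Replace
$N$ by the fibered product of $N$ and $N^+$ over $I_{V,Y}(a)$. This adds a
summand $B(d)$ to $E$, and also to $E'$, since $\Ext^1_B(E',B)=0$. Do the same
for $V'$. We now have a filtration $0=E_0\subset\dots\subset E_m=E$ with rank
one factors $L_j$, such that $N/E_{m-1}$ is locally free outside a finite set.
The $L_j$ are free, except that in case (b), $L_1$ and $L_2$ are twists of $L'$
and $L$, and $E_2$ is locally free. There is a filtration of $E'$ with the same
properties. Its factors are twists of the $L_j$, in the same order.

Choose successively general maps $s_m,\dots,s_2$ from very negative twists of
$L_m,\dots,L_2$ to $N$, and put
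\[
N_j=N/(E_{j-1}+\operatorname{im}s_{j+1}+\dots+\operatorname{im}s_m).
\]
Finally choose a general map $s_1$ from a very negative twist of $L_1$ to
$N_1$. We do not require $s_1$ to lift to $N$. Each $N_j$ is locally free
outside a finite set, because a general section of a bundle of rank $\ge3$
vanishes in codimension $\ge3$. Starting with $V_m=V$, apply $(1.2)$ to
\[
0\to L_j\to N_j\to I_{V_j,Y}(a_j)\to0
\]
and $s_j$. We get a biliaison from $V_j$ to a scheme $V_{j-1}$ on a divisor
$X_j$, both nonsingular off $\Sing Y$. The ideal of $X_j$ in $R$ has at most
$(c-2)+2$ generators.

We check the points of $\Sing Y$ at each step. As long as $V_j$ misses the
point and $L_j$ is free there, $N_j$ is free, and $X_j$ and $V_{j-1}$ miss the
point too. So only the steps $j=2,1$ at a node remain.

At a node, $\bar N=N/\sum_{i>2}\operatorname{im}s_i$ is
$E_2\oplus\OO\cong\OO^3$, and $N_2=L\oplus\OO$. The map $s_2$ has components
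$(\alpha,\iota)$ in $N_2$, with $\iota$ general in $L^*$ and, by (N2), $\alpha$
general in $\fm$. So $X_2$ is nonsingular by (N1), and so is
$V_1=X_2\cap\{\alpha=0\}$.

As a map to $\bar N$, $s_2$ consists of three general elements of $L^*$. Hence
$N_1\cong L'\oplus\OO$ by (N3). Let $(\alpha_0,\iota_0)$ be the components of
$L_1\to N_1$, so that $V_1$ has ideal $\iota_0(L')+(\alpha_0)$. Since $V_1$ is
a nonsingular curve through the node, $\alpha_0\in\fm$ and
$\iota_0(L')\not\subseteq\fm^2$. Thus $\iota_0$ is a minimal generator of
$L'^*$. The general map $s_1=(\alpha',\iota')$ has $\alpha'$ a unit. So $V_0$
misses the node, and $X_1$, which is defined by
$\alpha'\iota_0-\alpha_0\iota'$, is nonsingular by (N1).

This proves $V\approx V_0$. The same maps $s_j$ can be used for both
filtrations, and then they give the same $N_1$ and $V_0$. Hence
$V'\approx V_0$ also.

\section{The class of a module}

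Let $Y$ be a frame. Two $B$-modules are {\em matched} if they are quotients of
one module by free submodules. Fibered products show that this is an
equivalence relation, and it is compatible with direct sums. Write $\Omega_BM$
for the kernel of a surjection from a free $B$-module onto $M$.

\head{Definition.} We write $M\equiv_YM'$ if $\Omega_BM$ and $\Omega_BM'$ are
matched. A good pure scheme $V\subseteq Y$ missing $\Sing Y$ {\em represents}
$M$ on $Y$ if $M\equiv_Y(R/I_V)(a)$ for some $a$.

\bigskip
By $(1.3)$(a), all schemes representing $M$ on $Y$ lie in one class for
$\approx$, which we denote by $[M]_Y$.

\head{Lemma 2.1.} {\em We have $M\equiv_YM'$ in each of these cases.}
\begin{itemize}
\item[(a)] {\em $M'\subseteq M$, and $M/M'$ has projective dimension $\le2$
over $B$.}
\item[(b)] {\em $M,M'$ are modules over a hypersurface section $S$ of $Y$, and
$\Omega_SM$, $\Omega_SM'$ are isomorphic up to free summands.}
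\end{itemize}

\pf For any $M'\subseteq M$ with quotient $P$, there is an exact sequence
$0\to\Omega_BM'\to\Omega_BM\to\Omega_BP\to0$. Lifting a free cover $G$ of
$\Omega_BP$ gives
\begin{equation}\label{eq1}
0\to\Omega_B^2P\to\Omega_BM'\oplus G\to\Omega_BM\to0,
\end{equation}
which proves (a). For (b), note that $\Omega_BM\to\Omega_SM$ is surjective with
free kernel.

\head{Construction 2.2.} Let $Y$ be a frame for an admissible module $M$ with
$\rho\ge1$ generators. Let $S$ be a good hypersurface section of $Y$ containing
$\Supp M$. Since $M$ is pure, $\Omega_SM$ is reflexive of rank $\rho$, hence
locally free. Let $M^\dagger$ be the cokernel of a general map
$\Omega_SM\to S(b)^\rho$, $b\gg0$. It is pure, and by Bertini it is invertible
on a good divisor $V$ of $S$. By $(2.1)$(b) we have $M\equiv_YM^\dagger$. If
$\rho=1$, then $V$ represents $M$.

Suppose $\rho\ge2$. After a general change of basis, the first two generators
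$m_1,m_2$ of $M^\dagger$ have no common zero on $V$. Choose a general pair of
forms $u,v$ of the same large degree with $vm_1=um_2$. Such pairs generate
$\OO^2$ off $V$, and on $V$ they generate the line subbundle spanned by
$(m_1,m_2)$. So $D=Y\cap\{u=v=0\}$ misses $\Sing Y$, is nonsingular off $V$,
and meets $V$ in a finite set (empty in case (A)). We may add arbitrary
elements of $I_V$ to $u$ and $v$, so $D$ is nonsingular at these points as
well. Thus $V\cup D$ is mild.

There is a map from a twist of $(u,v)B$ to $M^\dagger$ sending $u,v$ to
$m_1,m_2$. Pushing out the inclusion $(u,v)B\subseteq B$ along it gives
\begin{equation}\label{eq2}
0\to M^\dagger\to M_1\to D(d)\to0 .
\end{equation}
The module $M_1$ is pure, and has length one at the generic points of its
support $V\cup D$. So it is admissible, and $Y$ is a frame for it. It has
$\rho-1$ generators, and $M_1\equiv_YM$ by $(2.1)$(a). Repeating the process,
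we see that {\em an admissible module is represented on every frame for it.}

\head{Theorem 2.3.} {\em For admissible $M$, the class $[M]_Y$ does not depend
on the frame $Y$.}

\pf We use induction on the number $\rho$ of generators. Given a frame for $M$,
adjoin a general equation vanishing on $\Supp M$, and then drop one of the old
equations. The result is again a frame for $M$. In $c-2$ such steps, any two
frames lead to a common one. So it suffices to compare $Y_f=W\cap\{f=0\}$ and
$Y_g=W\cap\{g=0\}$ when $S=Y_f\cap Y_g$ is good.

Apply $(2.2)$ to both frames with this $S$, and with the same $M^\dagger$ and
$u,v$. We may assume $M=M^\dagger$. If $\rho=1$, then $V$ represents $M$ on
both frames. Otherwise we get modules $M_f,M_g$ as in \eqref{eq2}, supported on
$V\cup D_f$ and $V\cup D_g$.

The singular locus of $W$ misses $S$, so it has codimension $\ge e-1$ in
$\PP^n$. Hence $\Pi=W\cap\{u=v=0\}$ misses it and is good. Let $F=uu'+vv'$ be a
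general element of $I_V\cap(u,v)$, and put $Y_F=W\cap\{F=0\}$. At a point of
$V\cap\Pi$ where, say, $m_1$ generates $M$, this ideal contains the regular
parameter $v-\gamma u$, with $\gamma$ a lifting of $m_2/m_1$. So $Y_F$ is
nonsingular there. Elsewhere on $V$ or $\Pi$, the differential $dF$ is a
general section of the conormal bundle, of rank $3$ or $2$ respectively. Thus
it has no zeros on $V\cup D_f\cup D_g$, and only simple zeros on $\Pi$. Off
$V\cup\Pi$, the singular points of $Y_F$ form the finite set
$Y_F\cap\Sing W$. Therefore $Y_F$ is a nodal frame for $M$, $M_f$ and $M_g$.

Let $B=W/(F)$, and let $K=\Omega_B^2D_f$ be the module of relations among
$u,v,f$. Since $f$ is a nonzerodivisor on $B/L$, projection to the last
coordinate gives
\[
0\to L'\to K\to L(-\deg f)\to0 .
\]
So $K$ is MCM. It is locally free, because $D_f$ misses $\Sing Y_F$.

Let $V_1,V_2$ represent $M_f,M$ on $Y_F$. Apply \eqref{eq1} to
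$M\subseteq M_f$ and take fibered products. We get a module $N$ mapping onto a
twist of $I_{V_2,Y_F}$ with free kernel, and onto a twist of $I_{V_1,Y_F}$ with
kernel the sum of a free module and a twist of $K$. Add to $N$, and to both
kernels, the free module $B(-\deg u)^2$, which is an extension of $L$ by $L'$.
Then $(1.3)$(b) gives $V_1\approx V_2$. By the induction hypothesis for $M_f$,
\[
[M]_{Y_f}=[M_f]_{Y_f}=[M_f]_{Y_F}=[M]_{Y_F}.
\]
In the same way $[M]_{Y_g}=[M]_{Y_F}$.

\bigskip
From now on we write simply $[M]$. Note that $[M(a)]=[M]$, and that $[R/I_V]$
is the class of $V$ when $V$ is good.

\head{Lemma 2.4.} {\em Let $Y$ be a frame for an admissible $M$, and let
$\Sigma\subseteq\PP^n$ be closed of codimension $\ge c$. Then $M$ is
represented on $Y$ by a scheme disjoint from $\Sigma$.}

\pf Let $V$ represent $M$. Generators of $\Ext^1_B(I_{V,Y},B)$ define an
extension $N$ of $I_{V,Y}$ by a free module, of rank $m$ say, with
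$\Ext^1_B(N,B)=0$. Locally $N$ has projective dimension $\le1$, so it is
locally free. As in $(1.2)$, the cokernel of a general map $B(-b)^m\to N$ is
the twisted ideal of a pure scheme. By Bertini this scheme is good and misses
$\Sigma$ and $\Sing Y$.

\section{Cohen--Macaulay modules}

\noindent
{\bf Proposition 3.1.} {\em Let $A$ be an envelope and $C$ an {\em MCM}
$A$-module. There is an {\em MCM} $A$-module $Q$ such that
$[M\oplus Q]=[M']$ for every exact sequence $0\to M'\to M\to C\to0$ of pure
$A$-modules.}

\pf Write $A=R/(f_1,\dots,f_c)$, and let $S_i$ be defined by the $f_j$ with
$j\ne i$. Starting with $C_0=C$, we construct MCM $A$-modules $C_i$. Take an
MCM approximation \cite{AB} over the Gorenstein ring $S_i$,
\[
0\to G_i\to N_i\to C_{i-1}\to0 .
\]
Here $N_i$ is MCM and $G_i$ has finite projective dimension, so $G_i$ is free
by the depth lemma. We have $f_iN_i\subseteq G_i$. Put $C_i=N_i/f_iN_i$, and
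let $Q_i=G_i/f_iN_i$ be the kernel of $C_i\to C_{i-1}$.

By induction $C_i$ has finite projective dimension over $R/(f_1,\dots,f_i)$.
Indeed, $C_{i-1}$ and $S_i$ have finite projective dimension over
$R/(f_1,\dots,f_{i-1})$, hence so does $N_i$, and $f_i$ is regular on $N_i$.
In particular $C_c$ is a free $A$-module.

Let $M_i=M\times_CC_i$, so that $M_0=M$ and $M_c\cong M'\oplus C_c$. The
$S_i$-module $P=M_{i-1}\times_{C_{i-1}}N_i$ contains $G_i$, with
$P/G_i=M_{i-1}$ and $P/f_iN_i=M_i$. Lifting $G_i$ to a free cover of $P$, we
find
\[
\Omega_{S_i}M_{i-1}=\Omega_{S_i}P\oplus G_i,\qquad
\Omega_{S_i}M_i=\Omega_{S_i}P\oplus f_iN_i .
\]
Now $f_iN_i=\Omega_{S_i}Q_i$, and $S_i$ is good. So $(2.1)$(b) gives
$[M_{i-1}\oplus Q_i\oplus T]=[M_i\oplus T]$ for every pure $A$-module $T$.
The frame used here varies with $i$, which is permitted by $(2.3)$. With
$Q=\bigoplus Q_i$ we obtain $[M\oplus Q]=[M'\oplus C_c]=[M']$.

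\head{Corollary 3.2.} {\em If $0\to M'\to M\to C\to0$ is exact, with $M$
admissible and $C$ a {\em CM} module, then $[M]=[M'\oplus C]$.}

\pf Take an envelope of $\Supp M$. Both $M$ and $M'\oplus C$ are submodules of
$M\oplus C$ with quotient $C$, so both classes equal $[M\oplus C\oplus Q]$.

\head{Definition.} For admissible CM modules we write $C\simeq C'$ if there is
a closed set $\Sigma$ of codimension $\ge c$, containing their supports, such
that $[T\oplus C]=[T\oplus C']$ for all admissible $T$ with support disjoint
from $\Sigma$. This is an equivalence relation.

\head{Lemma 3.3.} (a) {\em If $C\simeq C'$, then $[T\oplus C]=[T\oplus C']$
whenever $T\oplus C\oplus C'$ is admissible.}

(b) {\em If $C\oplus C'\oplus C''$ is admissible and {\em CM}, then
$C\simeq C'$ if and only if $C\oplus C''\simeq C'\oplus C''$.}

\pf For (a), take a frame for $T\oplus C\oplus C'$ and move $T$ off $\Sigma$ by
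$(2.4)$. The direct implication in (b) follows from (a). For the converse, let
$T$ have support disjoint from that of $C\oplus C'\oplus C''$. Take an envelope
of all the supports, and let $Q$ be given by $(3.1)$ for $C''$. Then
\[
[T\oplus C]=[T\oplus Q\oplus C\oplus C'']=[T\oplus Q\oplus C'\oplus C'']
=[T\oplus C'].
\]

\head{Proposition 3.4.} {\em If $D=R/(u_1,\dots,u_c)$ is a mild complete
intersection, then $D(a)\simeq0$ for all $a$.}

\pf Twisting $T$, we may take $a=0$. We prove the following by descending
induction on $j\le c-2$, for all $D$ and $T$:
\begin{itemize}
\item[$(*_j)$] if $T\oplus D$ is admissible, and $u_1,\dots,u_j$ kill $T$ and
define a good scheme, then $[T\oplus D]=[T]$.
\end{itemize}
For $j=c-2$ this is $(2.1)$(a), and $(*_0)$ gives the proposition.

Assume $(*_j)$, and let $T,D$ satisfy the hypotheses of $(*_{j-1})$. Let $W$ be
defined by $u_1,\dots,u_{j-1}$, and $S$ by all the $u_i$ except $u_j$. A
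general frame $Y\subseteq W$ for $T\oplus D$ contains no component of $S$. By
$(2.4)$ applied to $Y\cap S$, we may assume that $\Supp T$ misses $S$.

Choose general $g_1,b_i\in\Ann T$, of degrees making
\[
g=u_jg_1+\textstyle\sum_{i>j}b_iu_i
\]
homogeneous. Put $D_1=S/(g_1)$ and $D_2=S/(g)=S/(u_jg_1)$. These are mild.
Indeed, since its hypersurface section $D$ is mild, $S$ is reduced, and in case
(B) it has embedding dimension $\le3$ outside a finite set. So its general
section $D_1$ is mild, and meets $D$ only at nonsingular points of $S$.

On $W$, the form $g$ is general in an ideal defining $\Supp T\cup D$. On
$W/(g_1)$, it is general in an ideal defining $\Supp T\cup D_1$. So $W/(g)$,
$W/(g_1)$ and $W/(g_1,g)$ are good by $(1.1)$. Cut the last of these by general
forms vanishing on $\Supp T\cup D_1$, to get a mild complete intersection $A$.
It meets $D$ only in $D\cap D_1$, and coincides with $D_1$ near that set. Hence
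$A\cup D$ is mild.

Let $Q=\ker(A\to D_1)$ and $d=\deg u_j$. The kernel of $D_2\to D$ is $D_1(-d)$.
We find
\begin{align*}
[T\oplus D]&=[T\oplus D\oplus A(-d)]=[T\oplus Q(-d)\oplus D_2]
=[T\oplus Q(-d)]\\
&=[T\oplus Q(-d)\oplus D_1(-d)]=[T\oplus A(-d)]=[T].
\end{align*}
The second and fifth equalities come from $(3.2)$, the fourth from $(*_j)$ on
$W/(g_1)$, and the others from $(*_j)$ on $W/(g)$.

\bigskip
We can now pass from a pure module $M$ to its cycle $z(M)$.

\head{Proposition 3.5.} {\em There is an equivalence relation $\simeq$ on the
effective cycles with mild support, with the following properties.}
\begin{itemize}
\item[(a)] {\em For $C$ admissible and {\em CM}, $C\simeq0$ if and only if
$z(C)\simeq0$. In particular, mild complete intersections are $\simeq0$.}
\item[(b)] {\em If $Z+Z'+Z''$ has mild support, then $Z\simeq Z'$ if and only
if $Z+Z''\simeq Z'+Z''$.}
\item[(c)] {\em If $Z,Z'$ are reduced divisors on a good complete intersection
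$S$, and $Z'\sim Z+hH$, then $Z\simeq Z'$.}
\item[(d)] {\em If $Y$ is a frame for admissible modules $M,M'$ with reduced
cycles, and $M\equiv_YM'$, then $z(M)\simeq z(M')$.}
\end{itemize}

\pf Let $A$ be a mild complete intersection. High syzygies over $A$ are MCM, so
the Grothendieck group $G_0(A)$ of all graded $A$-modules is also that of the
MCM modules. By $(3.2)$ and $(3.3)$(b), MCM modules with the same class in
$G_0(A)$ are related by $\simeq$.

We claim that $z(C)=z(C')$ already implies $C\simeq C'$. The difference of
their classes is a combination of twists of modules $R/{\mathfrak p}$, with
${\mathfrak p}$ prime of height $>c$. By $(3.4)$ it suffices to express these,
after enlarging $A$, by twists of linear varieties of codimension $c$.

In case (A) we use Quillen's device \cite[\S7, proof of 5.11]{Q}. Choose
coordinates so that $P=R/{\mathfrak p}$ is finite over the subring $R_0$
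generated by the first $\dim P$ variables. Let $y$ be another variable, acting
on $P$ by $\varphi$. On $P[y]$, both $y-\varphi$ and $y$ are injective. The
first has cokernel $P$, and the second has cokernel $P$ with $y$ acting by
zero. The annihilator of $P[y]$ is a prime of height $\ge c$, so the two
cokernels have the same class once $A$ is enlarged. Repeating this, we make all
the variables outside $R_0$ act by zero. A free resolution over $R_0$ and a
Koszul complex finish the argument.

In case (B), the class of $k$ is the difference of two twists of any point.
A singular point $x$ of $A$ can be expressed by nonsingular points, as follows.
Let $N$ be the section ring of the normalization of a component through $x$.
Choose $a,b\in N$ of the same large degree, with all their zeros over
nonsingular points of $A$, except for one simple zero of $a$ over $x$. Then
$N/aN$ and $N/bN$ have the same class. Finally, a nonsingular point is the
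difference of two twists of a general line through it, and adding such lines
keeps the curve mild. This proves the claim.

In case (B), every effective cycle with mild support is some $z(C)$: take a sum
of section rings of its components. So $\simeq$ passes to cycles. In case (A),
all reduced pure schemes are mild, so the classes for $\simeq$ form a
cancellative monoid. Every cycle is a difference $z(C)-z(C')$, and the claim
gives a homomorphism from cycles to the group of this monoid. We write
$Z\simeq Z'$ when their images agree. In both cases (a) and (b) follow.

For (c), take a general $Z''\sim mH-Z$ on $S$. Then $Z+Z''$ and $Z'+Z''$ are
mild complete intersections, and we cancel $Z''$.

For (d), follow $(2.2)$. Passing from $M$ to $M^\dagger$ changes the cycle as
in (c). Passing to $M_1$ adds a mild complete intersection, with mild union.
So $z(M)$ and $z(M')$ are equivalent to schemes representing $M$ and $M'$ on
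$Y$. These are equivalent to each other by $(1.3)$(a) and (c).

\section{Families of cycles}

We will show that every cycle is $\simeq0$. The first step treats rational
equivalences that are trivial to high order at the singular points.

\head{Lemma 4.1.} {\em Let $U$ be a reduced divisor on a frame $Y$, and assume
that $\Sigma=\Sing U\cup\Sing Y$ is finite. There is an integer $\mu\ge1$ with
the following property. Let $\psi$ be a rational function on $U$ such that
$\psi-1$ vanishes to order $\mu$ at the points of the normalization over
$\Sigma$. Let $Z_0,Z_\infty$ be its divisors of zeros and poles, and assume
that $Z_0+Z_\infty$ is reduced and good. Then $Z_0\simeq Z_\infty$.}

\pf Let $N$ be the section ring of the normalization of $U$, and take
$0\to K\to G\to N\to0$ with $G$ free over $B$. Since $N$ satisfies $S_2$, the
module $K$ is locally free off $\Sing Y$. Let $\fq$ be the annihilator of the
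module of endomorphisms of $K$ modulo those factoring through free modules. It
is the unit ideal off $\Sigma$. Choose $\mu$ so that $\fq$ contains the
$\mu$-th power of the maximal ideal at each point of $\Sigma$.

The ideal $\{b\in N: b(\psi-1)\in\fq N\}$ then defines $Z_\infty$. Take a
general element $b$ of it, of degree $d$, and put $a=b\psi$. The divisors of
$a$ and $b$ are $Z_0+Z$ and $Z_\infty+Z$, where $Z_0+Z_\infty+Z$ is reduced and
misses $\Sigma$, hence is mild. So $N/aN$ and $N/bN$ are admissible, and $Y$ is
a frame for both.

Lift multiplication by $a$ to $G$, and let $a_K$ be its restriction to $K$.
With the inclusion $K\subseteq G$ it gives an exact sequence
\[
0\to K(-d)\stackrel{\varphi_a}{\longrightarrow}K\oplus G(-d)
\to\Omega_B(N/aN)\to0,
\]
and likewise for $b$. Since $a-b\in\fq N$, the map $a_K-b_K$, and with it
$\varphi_a-\varphi_b$, factors through a map $\lambda:K(-d)\to G'$ with $G'$
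free. Then $(\varphi_a,\lambda)$ and $(\varphi_b,\lambda)$ have isomorphic
cokernels. These map onto $\Omega_B(N/aN)$ and $\Omega_B(N/bN)$ with kernel
$G'$. Thus $N/aN\equiv_YN/bN$, and we conclude by $(3.5)$(d),(b).

\bigskip
To remove the condition on $\psi$, we move the singular points by a link in
$\PP^n\times\PP^1$. Subscripts will denote fibers over $\PP^1$, and local
assertions refer to points lying over points of codimension $\le e$ in $\PP^n$.

\head{Lemma 4.2.} {\em Let $\Gamma\subseteq\PP^n\times\PP^1$ be integral of
codimension $c$, dominating $\PP^1$, with $\Gamma_0$ and $\Gamma_\infty$ good.
Assume that $\Gamma$ is nonsingular, and that $\Gamma\to\PP^n$ is finite and is
a closed immersion outside a finite set $\Sigma\subseteq\PP^n$. Let
$\Lambda=\Gamma\cup\Gamma'$ be cut out by $c$ general forms of large bidegree
vanishing on $\Gamma$.}
\begin{itemize}
\item[(a)] {\em $\Gamma'$, $\Gamma'_0$, $\Gamma'_\infty$ are nonsingular, and
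$\Lambda_0,\Lambda_\infty$ are mild complete intersections.}
\item[(b)] {\em The image of $\Gamma'$ misses $\Sigma$. The map
$\Lambda\to\PP^n$ is finite, and is a closed immersion outside $\Sigma\cup\Xi$,
where $\Xi$ is a finite set, empty in case {\em (A)}.}
\item[(c)] {\em In case {\em (B)}, given a finite set $\Theta\subseteq\PP^1$,
we may assume that $\Lambda_\theta$ misses $\Xi$ for all $\theta\in\Theta$.}
\end{itemize}

\pf (a) This is the usual argument for general links (cf.\ \cite[\S4]{PS}). Off
$\Gamma$ use Bertini. Along $\Gamma$, the differentials of the forms make a
general $c\times c$ matrix. It has corank $\le1$, and its determinant defines a
nonsingular divisor. Where the corank is one, $\Lambda$ is a divisor $zw=0$ on
a nonsingular variety, with $\Gamma=\{z=0\}$, and $w|_\Gamma$ is the
determinant up to a unit. So $\Gamma'=\{w=0\}$ is nonsingular. The same
reasoning applies to the two fibers.

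(b) For $x\in\PP^n$, let $\varphi_x$ be the binary form defining the fiber of
$\Gamma$ over $x$. It is constant off the image $U$ of $\Gamma$. On
$\{x\}\times\PP^1$ our forms are $\varphi_xq_1,\dots,\varphi_xq_c$, and since
the bidegree is large, the binary forms $q_i$ can be prescribed arbitrarily.
A common zero of the $q_i$ imposes $c-1$ conditions. A common zero scheme of
length $\ge2$ imposes $2(c-1)$ conditions, and vanishing identically imposes
more than $n$.

Let $\Xi$ consist of the points $x\in U$ where the $q_i$ have a common zero,
and the points $x\notin U$ where they have a common zero scheme of length
$\ge2$. It has codimension $\ge2(c-1)\ge c+1$ and misses $\Sigma$. Outside
$\Sigma\cup\Xi$ the fibers of $\Lambda$ have length $\le1$. At the points of
$\Gamma$ over $\Sigma$ the forms generate the ideal of $\Gamma$, so $\Gamma'$
has no point over $\Sigma$.

(c) For $x\notin U$, requiring $x\in\Xi\cap\Lambda_\theta$ imposes $2c-1>n$
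conditions. For $x$ on the surface $U$, either all $q_i$ vanish at $\theta$,
which is $c>2$ conditions, or $x$ lies on the curve $\Gamma_\theta$ and there
are $c-1>1$ conditions.

\head{Proposition 4.3.} {\em Every effective cycle with mild support is
$\simeq0$.}

\pf By $(3.5)$(b) it suffices to treat an integral mild scheme $V$. Let $t$ be
the coordinate on $\PP^1$.

\medskip
{\em Case} (A). Here the differences $Z-Z'$ with $Z\simeq Z'$ form a subgroup
$\mathcal N$ of the group of cycles. Let $U$ be any variety of codimension
$c-1$. Let $\OO$ be its semilocal ring at its singular points of codimension
one, and $\widetilde\OO$ the normalization of $\OO$. (If there are no such
points, both are the function field.) We claim that
$\operatorname{div}\psi\in\mathcal N$ for every unit $\psi$ of $\widetilde\OO$.

Suppose first that $\psi$ is nonconstant, has only simple zeros and poles, and
satisfies $\widetilde\OO=\OO[\psi]$. The closure $\Gamma$ of its graph is then
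the normalization of $U$ in codimension one, so $(4.2)$ applies. The image $U'$
of $\Gamma'$ is good. So is a general frame containing $U'$, because $c-2$
general sections of the conormal bundle of $U'$ are independent outside
codimension two. Applying $(4.1)$ to the function $t$ on $U'$ gives
$\Gamma'_0\simeq\Gamma'_\infty$. Since $\Lambda_0\simeq0\simeq\Lambda_\infty$,
we get $\operatorname{div}\psi=\Gamma_0-\Gamma_\infty\in\mathcal N$.

Such functions generate the group of units of $\widetilde\OO$. To see this,
note that for a maximal ideal $\fm$ of $\OO$, the algebra
$\widetilde\OO/\fm\widetilde\OO$ is a product of truncated polynomial rings in
one variable over finite separable extensions of $\OO/\fm$. So the elements
generating it form a dense open set. Let $a,b$ be general sections of $\OO(m)$,
$m\gg0$, on the normalization of $U$. By Nakayama's lemma, $a/b$ is a function
of the kind just considered. This remains true if $a$ is required to vanish on
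a given prime divisor not contained in the singular locus, and the other zeros
and poles of $a/b$ avoid any given finite set of prime divisors. Multiplying a
unit $\psi$ by such functions and their inverses, we make its zeros and poles
simple. Then $\psi a/b$ and $a/b$ are both of the required kind, for general
$a,b$. The claim follows.

If $V$ is a point, it is a complete intersection. Otherwise suppose that $V$
lies in a linear space of dimension $>\dim V+1$. Project it birationally, from
a general point of that space, onto a variety $V'$ in a hyperplane $y=0$. Let
$U$ be the cone of the projection, and choose the other coordinates to vanish
at its vertex. On $V$ we have $y=\varphi$, where $\varphi$ is a section of
$\OO(1)$ on the normalization of $V'$. The singular divisors of $U$ are cones,
so $(y-\varphi)/y$ is a unit of $\widetilde\OO$. Its divisor is $V-V'$. Thus
$V\simeq V'$. Repeating this, we reach a hypersurface in a linear space, which
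is a reduced complete intersection.

\medskip
{\em Case} (B). By $(3.5)$(c) we may assume that $V$ is nonsingular and
irreducible. Let $p:k^{n+1}\to k^4$ be a projection embedding $V$ in $\PP^3$,
and let $\iota:k^4\to k^{n+1}$ be a general linear map. Consider
\[
\pi:V\times\PP^1\to\PP^n,\qquad (x,t)\mapsto t_0x+t_1\iota p(x).
\]
Two points have the same image when
$\iota(t_1p(x)-\lambda t_1'p(x'))=\lambda t_0'x'-t_0x$ for some $\lambda\ne0$.
If the argument of $\iota$ is zero, this forces the points to coincide.
Otherwise it imposes $n+1\ge5$ conditions on $\iota$. There are five
parameters, and fewer if $t=t'$ or $\{t,t'\}=\{0,\infty\}$. The same count,
with four parameters, excludes base points and zeros of the differential.
So $\pi$ is an immersion identifying only finitely many pairs of points, and
$\Gamma=V\times\PP^1$ is embedded in $\PP^n\times\PP^1$ as in $(4.2)$. The
fibers $\Gamma_0=V$ and $\Gamma_\infty\subseteq\PP^3$ are disjoint.

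This $\PP^3$ is a frame. Over it, the section rings of $\Gamma_\infty$ and of a
line both have projective dimension two. So $\Gamma_\infty\simeq0$ by
$(2.1)$(a) and $(3.5)$(d). It remains to show $\Gamma_0\simeq\Gamma_\infty$.

Let $\Theta\subseteq\PP^1$ be a finite set containing $0$ and $\infty$, and
choose $\Lambda$ as in $(4.2)$(c). Then $\Gamma'$ is the normalization of its
image $U'$, and $\Sing U'\subseteq\Xi$. A general complete intersection $Y$ of
codimension $c-2$ containing $U'$ is singular only at points of $\Xi$, and
where $c-2$ general sections of the conormal bundle of $U'$ become dependent.
So $Y$ is a frame, and $\Sing Y$ misses the curves $\Gamma'_\theta$,
$\theta\in\Theta$. Hence the values of $t$ at the points of $\Gamma'$ over
$\Sing U'\cup\Sing Y$ form a finite set $\Delta$ disjoint from $\Theta$. Let
$\mu$ be as in $(4.1)$.

There is a cofinite subset of $\PP^1$, containing $0$ and $\infty$, over which
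the $\Gamma'_\theta$ are nonsingular and the $\Lambda_\theta$ are pairwise
disjoint mild complete intersections. Let $\sigma\in k(t)$ have simple zeros
and poles, all in this subset, and suppose that $\sigma-1$ vanishes to order
$\mu$ on $\Delta$. By $(4.1)$, the sum of the $\Gamma'_\theta$ over the zeros
of $\sigma$ is equivalent to their sum over the poles. Since
$\Gamma_\theta+\Gamma'_\theta\simeq0$, we deduce from $(3.5)$(b) that
\begin{equation}\label{eq3}
\sum_{\sigma(\theta)=0}\Gamma_\theta\simeq
\sum_{\sigma(\theta)=\infty}\Gamma_\theta .
\end{equation}

Make this construction twice. First take $\Theta=\{0,\infty\}$, obtaining
$\Delta_1$, and then take $\Theta=\{0,\infty\}\cup\Delta_1$, obtaining
$\Delta_2$. As $\Delta_1$ and $\Delta_2$ are disjoint, there is a function
$\sigma$ agreeing to high order with $1$ on $\Delta_1$ and with $t$ on
$\Delta_2$. A general such function of large degree has simple zeros and poles,
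outside any given finite set. Apply \eqref{eq3} to $\sigma$ with the first
link, and to $t/\sigma$ with the second. The fibers of $\Gamma$ that occur are
pairwise disjoint, so we may cancel, and we find $\Gamma_0\simeq\Gamma_\infty$.

\head{Corollary 4.4.} {\em If $M$ is admissible and $M/M'$ is {\em CM}, then
$[M]=[M']$.}

\pf Combine $(3.2)$, $(3.3)$(a), $(3.5)$(a) and $(4.3)$.

\section{The theorems of Rao and Gaeta}

From here on, nonsingular has its usual meaning. For a pure module $M$ put
\[
\DD(M)=\tau_{>c}\RHom_R(M,R),
\]
an object of the derived category of graded $R$-modules, and write $\DD(V)$ for
$\DD(R/I_V)$. The use of this complex in liaison goes back to Schenzel
\cite{Sch}.

\head{Theorem 5.1.} {\em Let $V,V'$ be reduced equidimensional subschemes of
$\PP^n$ of codimension $c\ge3$, over an algebraically closed field of
characteristic zero. The following are equivalent.}
\begin{itemize}
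\item[(i)] {\em $V$ and $V'$ are in the same even Gorenstein liaison class.}
\item[(ii)] {\em $\DD(V)$ and $\DD(V')$ are isomorphic up to twist.}
\item[(iii)] {\em There are reduced schemes $V=V_0,V_1,\dots,V_m=V'$ and normal
{\em ACM} varieties $X_i$, such that $V_{i-1}$ and $V_i$ are Weil divisors on
$X_i$ with $V_i\sim V_{i-1}+h_iH$.}
\end{itemize}
{\em In {\em (iii)} the ideal of each $X_i$ can be taken to have at most $c$
generators. If $V$ and $V'$ are nonsingular of dimension $\le1$, then in
addition all the $V_i$ and $X_i$ can be taken nonsingular.}

\pf An elementary biliaison on a generically Gorenstein ACM scheme is the
composite of two Gorenstein links \cite[3.5]{GDB}. So (iii) implies (i).

For (i) $\Rightarrow$ (ii), let pure schemes $V,V'$, not necessarily reduced,
be linked to $Z$ by Gorenstein ideals $J,J'$. Choose a complete intersection
$A=R/\fa$ of codimension $c$ with $\fa\subseteq J\cap J'$. By duality, $0:_AJ$
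is a principal ideal $qA$, isomorphic to a twist of $R/J$, and $A/qA$ is CM.
We have $0:_AI_Z=q(J:I_Z)A=qI_VA$. So $R/(\fa:I_Z)$ contains a twist of
$R/I_V$ with CM quotient, and likewise for $V'$. An inclusion with CM quotient
induces an isomorphism on $\DD$, and (ii) follows.

Now assume (ii). We work in case (B) if $V$ and $V'$ are nonsingular curves,
and in case (A) otherwise. All the remaining assertions follow from
$V\approx V'$, since normal curves are nonsingular. By $(2.4)$ and the
implications already proved, we may move $V'$ so that $V\cup V'$ is mild. Let
$M=R/I_V$, and let $M'$ be a twist of $R/I_{V'}$ with $\DD(M)\cong\DD(M')$.

We first realize this isomorphism over a mild complete intersection. As $M$ and
$M'$ are pure, the cohomology of both complexes is killed by an ideal $\fa$ of
height $\ge c+2>e$. We use a standard consequence of the Artin--Rees lemma:
over a noetherian graded ring $R'$, the category of bounded complexes with
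finitely generated cohomology supported on $V(\fa)$, taken inside the derived
category, is the direct limit of the bounded derived categories of the rings
$R'/\fa^l$.

Both $\DD(M)$ and $\DD(M')$ are naturally complexes over
$R'=R/(I_V\cap I_{V'})$, so they come from $R'/\fa^l$ for some $l$. Applying
the same fact to $R$, we see that they are isomorphic over $R/\fa^l$ for large
$l$. Let $A$ be defined by $c$ general forms in $I_V\cap I_{V'}\cap\fa^l$. It
is mild by $(1.1)$, and the two complexes are isomorphic over $A$. Since $A$ is
Gorenstein, this means
\[
\tau_{>0}\RHom_A(M,A)\cong\tau_{>0}\RHom_A(M',A).
\]

By \cite{AB} there is an exact sequence of $A$-modules
$0\to M\to P\to C\to0$, with $P$ of finite projective dimension and $C$ MCM.
Dualize a finite free resolution of $P$, and continue it to the left by a free
resolution of $\Hom_A(P,A)$. The result is a free resolution of
$\tau_{>0}\RHom_A(M,A)$, so it is unique up to trivial summands. We recover $P$
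as the cokernel of the transpose of its differential from degree $0$ to degree
$1$. Hence $P$ and the corresponding module for $M'$ agree up to free summands.
Adding these, we get one pure $A$-module $P$ containing both $M$ and $M'$ with
CM quotients. By $(4.4)$, $[M]=[P]=[M']$, that is, $V\approx V'$.

\head{Corollary 5.2.} {\em Two nonsingular curves in $\PP^n$, $n\ge4$, are
joined through nonsingular curves by elementary biliaisons on nonsingular
{\em ACM} surfaces if and only if their Rao modules are isomorphic up to shift.}

\pf For a curve $V$, the only cohomology of $\DD(V)$ is $\Ext_R^n(R/I_V,R)$.
By local duality it is a twist of the dual of $H^1_*({\mathcal I}_V)$.

\head{Corollary 5.3.} {\em Every reduced {\em ACM} scheme of codimension $\ge3$
is obtained from a linear variety by biliaisons on normal {\em ACM} varieties.
For a finite set of points or a nonsingular {\em ACM} curve, these varieties
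can be taken nonsingular.}

\pf In this case $\DD(V)=0$.

\head{Corollary 5.4.} {\em Two reduced schemes of codimension $\ge3$ in the
same Gorenstein liaison class are joined by links through divisors $mH-K$ on
normal {\em ACM} varieties, where $K$ is the canonical class.}

\pf After one general complete intersection link, which is of this form, we may
assume the liaison is even. Each biliaison in $(5.1)$(iii) is a composite of
two such links on $X_i$ (\cite[5.14]{KMMNP}, or the proof of \cite[3.5]{GDB}).

\head{Example 5.5.} Let $V\subseteq\PP^3$ be defined by the square of the ideal
of a point $x$. It is evenly Gorenstein linked to $x$ \cite[3.9]{GDB}. An ACM
curve in $\PP^3$ satisfying $G_1$ is a local complete intersection. So
biliaisons on such curves preserve the property of being locally in the linkage
class of a complete intersection, which $V$ does not have \cite[5.13]{HU}.
Thus $(5.1)$ fails for nonreduced schemes, even if normality is weakened to
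$G_1$.

\head{Example 5.6.} Over ${\mathbb C}$, let $V$ be the Segre threefold
$\PP^1\times\PP^2$, in a hyperplane of $\PP^6$. It is nonsingular and ACM of
codimension three. A nonsingular fourfold in $\PP^6$ has Picard group
${\mathbb Z}H$ \cite{L}. By the Lefschetz theorem, the same holds for every
nonsingular divisor on it. Hence $V$ lies on no nonsingular fourfold, and the
last assertion of $(5.1)$ fails in dimension three.

\section{Conclusion}

For reduced schemes in characteristic zero, even Gorenstein liaison is thus
generated by linear equivalence of Weil divisors on normal ACM varieties,
modulo hyperplane sections. By $(5.5)$, the more general schemes of \cite{GDB}
are still needed in the nonreduced case. Our chains both ascend and descend.
Unlike the determinantal case, this cannot be avoided in general
\cite[3.9]{H3}.

Two questions are not settled here. One is whether the nonsingular form of
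$(5.1)$ holds for surfaces, the one dimension between $(5.2)$ and $(5.6)$. The
other is whether $(5.1)$ holds in positive characteristic. We used
characteristic zero for Bertini's theorem and for the separability in $(4.3)$.

\end{document}
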